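\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{Ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}

\def\epsilon{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dist}{\operatorname{dist}}

\title{Convex Polytopes without Closed Geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper shows that the boundary of a convex polytope need not contain any closed geodesic, simple or not. Let $d$ be a multiple of four. We prove that a polytope in $\R^{d+1}$ has no closed geodesic as soon as its facet normals are generic and it is close enough to a given smooth strictly convex body. In fact, no trajectory on such a polytope crosses a facet twice with the same velocity. We also show that polytopes with rational vertices and no closed geodesic are dense among convex bodies. As applications, we obtain a flat cone metric without regular closed geodesics on every closed oriented piecewise linear $d$-manifold, and we extend Gruber's theorem on typical convex surfaces to $\R^{d+1}$.
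\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{bigsec:intro}

\subsection{Closed geodesics on convex polytopes}
Let $P$ be a convex polytope with non-empty interior in $\R^{d+1}$, where $d\ge 2$. The length metric on $\partial P$ is flat outside the union of the faces of dimension at most $d-2$, which we call the \emph{singular set}. A \emph{geodesic} on $P$ is a unit speed curve in $\partial P$ which is locally a shortest path. It is \emph{closed} if it is periodic. Closed geodesics may intersect themselves, and they always avoid the singular set (Lemma~\ref{lem:regular}).

When $d=2$, the boundary of $P$ is a convex flat cone sphere. A classical question asks whether every flat cone surface has a closed geodesic avoiding the singularities; see~\cite[Problem~1]{HMSZ}. For the double of a polygon, this is the question of the existence of a periodic billiard path. Masur~\cite{Mas86} gave a positive answer when the holonomy is finite. For triangles with angles at most $112.3^\circ$, a positive answer follows from~\cite{Sch09,TGMM}. A recent preprint of Forni~\cite{Forni} announces a positive answer for every closed flat cone surface. In the smooth setting, Lyusternik and Fet~\cite{LF} proved that closed geodesics exist on every closed Riemannian manifold, in any dimension.

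The known negative results for polyhedra concern geodesics with few self-intersections. By the Gauss--Bonnet formula, a generic convex polyhedron has no \emph{simple} closed geodesic; see~\cite{Gal,Gru}. Fu and Tahar~\cite{FT} and Fu~\cite{Fu24} made this obstruction quantitative. On a convex flat cone sphere with positive curvature gap, they compare the length of a closed geodesic with the square root of its self-intersection number, and deduce uniform upper bounds for counting functions. Fu~\cite{Fu25} then studied the averages of these functions over moduli spaces. These results limit the number of closed geodesics of a given length, but do not exclude them. To our knowledge, no convex polytope without closed geodesics was known in any dimension, nor any closed flat cone manifold without regular closed geodesics.

In this paper, we show that such polytopes exist and are abundant. To state the results, we need two definitions. A \emph{ridge} of $P$ is a face of dimension $d-1$. A \emph{trajectory} is a geodesic which avoids the singular set and is not contained in a ridge.

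\begin{definition}\label{def:return}
A \emph{parallel return} on $P$ is a trajectory $\gamma\colon[0,T]\to\partial P$ which crosses at least one ridge, starts and ends in the relative interior of the same facet, and satisfies $\gamma'(0)=\gamma'(T)$.
\end{definition}

A closed geodesic gives a parallel return with $\gamma(0)=\gamma(T)$.

\begin{definition}\label{def:generic}
Let $\nu_1,\ldots,\nu_n\in\mathbb S^d$ be the unit outer normals of the facets of $P$. We say that $P$ is \emph{generic} if every polynomial with rational coefficients which vanishes at $(\nu_1,\ldots,\nu_n)$ vanishes on all of $(\mathbb S^d)^n$.
\end{definition}

This condition holds for almost every choice of normals. It places no restriction on the distances from the facets to the origin. Our first main result is the following.

\begin{thm}\label{thm:generic}
Let $d$ be a positive multiple of four, and let $K\subset\R^{d+1}$ be a strictly convex body with smooth boundary. There exists $\delta>0$, depending only on $K$, such that every generic polytope within Hausdorff distance $\delta$ of $K$ has no parallel return. In particular, it has no closed geodesic.
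\end{thm}

Note that $\delta$ depends neither on the number of facets nor on the length of the geodesics. Thus, for all large $n$, the space of polytopes with $n$ facets contains a non-empty open set on which the counting function of closed geodesics vanishes identically almost everywhere.

The second main result shows that transcendental coordinates are not needed.

\begin{thm}\label{thm:rational}
Let $d$ be a positive multiple of four. The polytopes with rational vertices and no parallel return are dense in the space of convex bodies in $\R^{d+1}$. In particular, there is a convex polytope in $\R^5$ with integer vertices and no closed geodesic.
\end{thm}

\begin{remark}
Neither hypothesis on the polytope can be removed from Theorem~\ref{thm:generic}. Example~\ref{ex:belt} gives polytopes arbitrarily close to the ball which have a closed geodesic. Example~\ref{ex:prism} gives, in every dimension, a non-empty open set of polytopes which all have a closed geodesic.
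\end{remark}

\begin{remark}
We do not settle the dimensions which are not multiples of four. Our proof shows that the holonomy along a would-be closed geodesic is a rotation without fixed vectors. If $d$ is odd, every rotation of $\R^d$ has a fixed vector. If $d=2$, the holonomy is trivial along every loop which is null-homologous in the complement of the vertices. The method therefore says nothing in these dimensions, and in particular nothing about polygonal billiards. We do not know whether Theorem~\ref{thm:generic} holds for $d=6,10,14,\ldots$.
\end{remark}

\subsection{Applications}
In this subsection, $d$ is a positive multiple of four. The first application concerns random polytopes.

\begin{cor}\label{cor:random}
Let $\nu_1,\nu_2,\ldots$ be independent uniform random points of $\mathbb S^d$. Almost surely, for all sufficiently large $n$, the set
$$
P_n=\{x\in\R^{d+1} : \langle \nu_i,x\rangle\le 1 \text{ for } 1\le i\le n\}
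$$
is a polytope without closed geodesics.
\end{cor}

A \emph{flat cone metric} on a closed piecewise linear $d$-manifold is a length metric for which the simplices of some triangulation are Euclidean. Its singular set is the union of the closed $(d-2)$-simplices around which the total angle differs from $2\pi$. A closed geodesic is \emph{regular} if it avoids the singular set. The next corollary shows that, in the oriented case, topology never forces such a geodesic to exist.

\begin{cor}\label{cor:manifolds}
Every closed oriented piecewise linear manifold of dimension $d$ carries a flat cone metric without regular closed geodesics.
\end{cor}

Gruber~\cite{Gru} proved that the boundary of a typical convex body in $\R^3$, in the sense of Baire, contains no closed geodesic. Typical convex bodies are not polytopes, but our theorems imply the same statement in $\R^{d+1}$.

\begin{cor}\label{cor:typical}
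The convex bodies in $\R^{d+1}$ whose boundary contains a closed geodesic form a meager set for the Hausdorff metric.
\end{cor}

\subsection{Proof strategy}
The holonomy along a closed sequence of facets is a rational function of their normals, and a parallel return forces it to have a fixed vector. It is therefore enough to find \emph{one} choice of normals for which there is no fixed vector. These normals need not come from a polytope, and they need not be real.

The difficulty is that a long trajectory crosses each facet many times and in many directions, so that arbitrarily long cancellations could occur in its holonomy. We control them as follows. A trajectory on a polytope close to $K$ follows a geodesic of $\partial K$ for a definite time. We place finitely many disjoint \emph{screens} on $\partial K$ so that every short geodesic segment crosses one of them exactly once. The word which records the crossings of a trajectory then has only bounded cancellation.

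Next, we choose normals with coordinates in the $5$-adic field $\Q_5$ so that each crossing of a screen contributes a quarter turn to the holonomy. In $\Q_5^4$, suitable quarter turns play ping-pong and expand every vector in forward or in backward time. We use one family of screens for each of the $d/4$ blocks of $\Q_5^d$. A periodic vector cannot be expanded in this way, which proves Theorem~\ref{thm:generic}. The expansion persists under $5$-adic perturbations of the normals, and Theorem~\ref{thm:rational} follows by simultaneous real and $5$-adic approximation.

The algebraic step has classical sources. Free groups of rotations without fixed vectors were constructed by Dekker~\cite{Dek} in dimensions divisible by four, and by Deligne and Sullivan~\cite{DS} in all even dimensions at least four. These results do not apply directly here, because the holonomy around a singular face fixes a subspace of codimension two. Replacing $\R$ by another local field in order to play ping-pong is an idea of Tits~\cite{Tits}. The perturbation step is a version of the familiar openness of uniform hyperbolicity.

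\subsection{Organization}
In Section~\ref{bigsec:holonomy}, we describe the holonomy of a polytope and compare its trajectories with smooth geodesics.

In Section~\ref{bigsec:screens}, we construct the screens and study the crossing words.

In Section~\ref{bigsec:adic}, we construct the $5$-adic normals.

In Section~\ref{bigsec:proofs}, we prove Theorems~\ref{thm:generic} and~\ref{thm:rational}, deduce the corollaries, and give the examples.

\section{Polytopes and Holonomy}\label{bigsec:holonomy}

In this section, $P$ is a convex polytope in $\R^{d+1}$ with facets $F_1,\ldots,F_n$ and unit outer normals $\nu_1,\ldots,\nu_n$.

\subsection{Trajectories}
We first recall why closed geodesics avoid the singular set.

\begin{lemma}\label{lem:regular}
Every closed geodesic on $P$ is a trajectory. In particular, a polytope with a closed geodesic has a parallel return.
\end{lemma}

\begin{proof}
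Let $\gamma$ be a closed geodesic, and let $F$ be a face of minimal dimension among the faces that $\gamma$ meets. Then $\gamma$ meets $F$ only in its relative interior. Assume that $\dim F\le d-2$. Near a point of $\gamma\cap F$, the boundary of $P$ is isometric to $\R^{\dim F}\times\partial C$, where $C$ is a convex polyhedral cone of dimension at least three containing no line. The projection of $\gamma$ to $\partial C$ is locally a constant speed shortest path through the apex.

Any two rays of $\partial C$ lie in a three-dimensional linear subspace which meets the interior of $C$. This subspace intersects $C$ in a convex cone whose face angles sum to less than $2\pi$. The two rays therefore make an angle less than $\pi$ on one side, and the path which follows them through the apex can be shortened. Hence the projection of $\gamma$ is locally constant.

It follows that the set of times at which $\gamma$ lies in $F$ is open and closed. Then $\gamma$ is a straight line contained in $F$, which is impossible. For the same reason, $\gamma$ is not contained in a ridge or in a facet.
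\end{proof}

A trajectory is straight inside each facet and crosses ridges transversally. It becomes straight across a ridge when one of the two adjacent facets is unfolded into the hyperplane of the other.

\subsection{Holonomy}
Let $\mathbb K$ be a field of characteristic zero. We equip $\mathbb K^{d+1}$ with the bilinear form $\langle x,y\rangle=\sum x_iy_i$, and we write
$$
S(\mathbb K)=\{x\in\mathbb K^{d+1}:\langle x,x\rangle=1\}.
$$
For $a,b\in S(\mathbb K)$ with $\langle a,b\rangle\ne-1$, we define
\begin{equation}\label{equ:rotation}
R(a,b)x=x-\frac{\langle x,a+b\rangle}{1+\langle a,b\rangle}(a+b)+2\langle x,a\rangle b.
\end{equation}
This is the reflection in $a^\perp$ followed by the reflection in $(a+b)^\perp$. It is an orthogonal map which sends $a$ to $b$ and fixes every vector orthogonal to $a$ and $b$. We have $R(a,a)=I$ and $R(b,a)=R(a,b)^{-1}$. If $a$ and $b$ are orthogonal, then $R(a,b)$ is the \emph{quarter turn} $a\mapsto b\mapsto -a$.

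A \emph{closed walk} $w$ is a sequence $(i_s)_{s\in\Z}$ in $\{1,\ldots,n\}$ together with a period $m\ge1$ of this sequence. Given $\nu\in S(\mathbb K)^n$, we set
$$
T_s=R(\nu_{i_s},\nu_{i_{s+1}})
\quad\text{and}\quad
\Delta_w(\nu)=\det\big(I-T_{m-1}\cdots T_0+\nu_{i_0}\nu_{i_0}^{\top}\big),
$$
provided that all the maps $T_s$ are defined. The function $\Delta_w$ is a polynomial with rational coefficients divided by a product of factors $1+\langle\nu_{i_s},\nu_{i_{s+1}}\rangle$.

A \emph{parallel field} along $w$ is a sequence of vectors $v_s\in\nu_{i_s}^\perp$ such that $v_{s+1}=T_sv_s$. The product $T_{m-1}\cdots T_0$ fixes $\nu_{i_0}$, so $\Delta_w(\nu)$ is the determinant of $I-T_{m-1}\cdots T_0$ on $\nu_{i_0}^\perp$. Hence $\Delta_w(\nu)=0$ if and only if there is a non-zero parallel field of period $m$.

Let $\gamma$ be a parallel return which visits the facets $F_{i_0},F_{i_1},\ldots,F_{i_m}=F_{i_0}$. The periodic extension of this sequence of indices is a closed walk, which we call the \emph{itinerary} of $\gamma$.

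\begin{lemma}\label{lem:vanish}
If $w$ is the itinerary of a parallel return on $P$, then $\Delta_w(\nu_1,\ldots,\nu_n)=0$.
\end{lemma}

\begin{proof}
The unfolding of $F_i$ into the hyperplane of an adjacent facet $F_{i'}$ is the rotation about their common ridge which sends $\nu_i$ to $\nu_{i'}$. Its linear part is $R(\nu_i,\nu_{i'})$. The successive velocities of the parallel return therefore form a non-zero periodic parallel field.
\end{proof}

\subsection{Chains}\label{sec:chains}
From now on, we fix a strictly convex body $K\subset\R^{d+1}$ with smooth boundary. We denote by $M$ the Riemannian manifold $\partial K$, and we fix $r>0$ such that $10r$ is less than the injectivity radius of $M$. For a unit tangent vector $v$, we denote by $c_v$ the geodesic of $M$ with $c_v'(0)=v$.

\begin{definition}\label{def:chain}
An \emph{$\epsilon$-chain} is a sequence of points $(p_s)_{s\in\Z}$ of $M$, together with times $t_s\in\R$, satisfying the following conditions:
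\begin{itemize}
    \item $0<t_{s+1}-t_s\le\epsilon$ for all $s$, and $t_s\to\pm\infty$ as $s\to\pm\infty$,
    \item for every $t\in\R$, there is a unit tangent vector $v$ such that
    $$
    \dist\big(p_s,c_v(t_s-t)\big)\le\epsilon\quad\text{whenever } |t_s-t|\le 4r.
    $$
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:shadow}
For every $\epsilon>0$, there exists $\delta>0$ with the following property. Let $P$ be a polytope within Hausdorff distance $\delta$ of $K$. For each $i$, let $q_i$ be a point of $M$ at Euclidean distance at most $\delta$ from $F_i$. If $(i_s)$ is the itinerary of a parallel return on $P$, then $(q_{i_s})$ is an $\epsilon$-chain for a suitable choice of times.
\end{lemma}

\begin{proof}
We extend a parallel return $\gamma\colon[0,T)\to\partial P$ periodically to $\R$. Once per period, the extension may jump between two points of the same facet, without changing its velocity. Let $t_s$ be the time at which it enters $F_{i_s}$.

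We argue by compactness. Consider polytopes $P_l$ converging to $K$, and let $\gamma_l$ be an extended parallel return on $P_l$, with an arbitrary origin of time. Since $M$ contains no segment, the diameters of the facets of $P_l$ tend to zero uniformly. It is therefore enough to show that a subsequence of $\gamma_l$ converges uniformly on $[-4r,4r]$ to a unit speed geodesic of $M$.

Let $N$ be the unit outer normal field of $M$. If points of $\partial P_l$ converge to $x\in M$, then any unit outer normals of $P_l$ at these points converge to $N(x)$.

When a trajectory with velocity $v$ passes from a facet with normal $a$ to a facet with normal $b$, formula~\eqref{equ:rotation} shows that its velocity changes by
$$
-\frac{\langle v,b\rangle}{1+\langle a,b\rangle}(a+b),\qquad\text{where } \langle v,b\rangle>0.
$$
Hence the velocity $v_l$ of $\gamma_l$ satisfies
\begin{equation}\label{equ:acceleration}
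v_l'=-N_l\,\mu_l,
\end{equation}
where $\mu_l$ is a positive measure supported on the crossing times and $N_l(t)$ is a unit outer normal of $P_l$ at $\gamma_l(t)$.

The periods of the curves $\gamma_l$ are bounded below. Otherwise, along a subsequence, all the vectors $N_l(t)$ would converge to a single unit vector, and~\eqref{equ:acceleration} would prevent $v_l$ from being periodic. Thus $\gamma_l$ has a bounded number of jumps in $[-4r,4r]$. On this interval, it differs by $o(1)$ from the continuous curve
$$
\bar\gamma_l(t)=\gamma_l(0)+\int_0^t v_l.
$$

Place the origin in the interior of $K$. For large $l$, the quantity $\langle N_l,\bar\gamma_l\rangle$ is bounded below by a positive constant. The identity
$$
\langle\bar\gamma_l,v_l\rangle'=1-\langle N_l,\bar\gamma_l\rangle\,\mu_l
$$
then shows that the measures $\mu_l$ have bounded mass on $(-4r,4r)$. After passing to a subsequence, we may assume that $\gamma_l$ converges uniformly to a Lipschitz curve $c$ in $M$ and that $\mu_l$ converges weakly to a measure $\mu$. By Helly's theorem, we may also assume that $v_l$ converges to $c'$ almost everywhere. We obtain $|c'|=1$ and $c''=-N(c)\mu$.

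Differentiating the relation $\langle c',N(c)\rangle=0$ gives $\mu=\langle c',dN(c')\rangle\,dt$. Therefore
$$
c''=-\langle c',dN(c')\rangle\,N(c),
$$
which is the geodesic equation of $M$.
\end{proof}

\section{Screens and Crossing Words}\label{bigsec:screens}

In this section, we associate a word to each $\epsilon$-chain and show that it has bounded cancellation. We fix a positive integer $k$, which will later be equal to $d/4$.

\subsection{Screens}

\begin{definition}\label{def:screen}
A \emph{screen} is a pair $(B,h)$, where $B$ is a closed ball in $M$ of diameter less than $r$ and $h$ is a smooth function on $M$. Its \emph{core} is the compact set $B\cap h^{-1}(0)$. The screen \emph{catches} a unit tangent vector $v$ if:
\begin{itemize}
    \item the derivative of $h\circ c_v$ is positive on $[-4r,4r]$,
    \item there is $\tau\in(0,r)$ such that $h(c_v(\tau))=0$ and $c_v(\tau)$ lies in the interior of $B$.
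\end{itemize}
\end{definition}

The vectors caught by a given screen form an open set.

\begin{lemma}\label{lem:screens}
There exist finitely many screens with pairwise disjoint cores, divided into $k$ families, such that every unit tangent vector is caught by a screen of each family.
\end{lemma}

\begin{proof}
Let $v$ be a unit tangent vector at $x$. There is a smooth function $h$ on $M$ such that $h(\exp_x y)=\langle y,v\rangle$ for $|y|\le 5r$. It satisfies the first condition of Definition~\ref{def:screen} for all vectors close to $v$. Hence the unit tangent bundle is covered by finitely many compact sets $Q$, each equipped with a function $h_Q$ which satisfies this condition for all $v\in Q$.

We treat the pairs consisting of a family and a set $Q$ one after another. At each step, we add to the family finitely many screens which catch all the vectors of $Q$.

Let $Z$ be the union of the cores already constructed, and let $v\in Q$. The set $Z$ is a finite disjoint union of compact sets of diameter less than $r$, whereas $c_v([0,r])$ is connected and has diameter $r$. Hence there is $\tau\in(0,r)$ with $c_v(\tau)\notin Z$. Let $B$ be a closed ball centered at $c_v(\tau)$, disjoint from $Z$ and of diameter less than $r$. There exist a neighborhood $O$ of $v$ and an open interval $J$ around $h_Q(c_v(\tau))$ such that, for every $\lambda\in J$, the screen $(B,h_Q-\lambda)$ catches all the vectors of $O$.

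We cover $Q$ by finitely many such neighborhoods and choose pairwise distinct numbers $\lambda$ in the corresponding intervals. The new cores are disjoint from $Z$. They are also pairwise disjoint, since they lie in different level sets of $h_Q$.
\end{proof}

We fix such screens $(B_j,h_j)$, indexed by distinct positive integers $j$. We denote the index sets of the families by $J_1,\ldots,J_k$. We choose $\beta>0$ so small that the compact sets
$$
D_j=B_j\cap\{|h_j|\le\beta\}
$$
are pairwise disjoint. We divide each of them into two sides,
$$
D_j^-=D_j\cap\{h_j<0\}\quad\text{and}\quad D_j^+=D_j\cap\{h_j\ge0\}.
$$

\subsection{Crossing words}
For $1\le\alpha\le k$, let $\Gamma_\alpha$ be the free product of cyclic groups of order four with generators $\xi_j$, where $j\in J_\alpha$. Let
$$
\Gamma=\Gamma_1\times\cdots\times\Gamma_k.
$$
Every element of $\Gamma_\alpha$ has a unique reduced expression $\xi_{j_L}^{n_L}\cdots\xi_{j_1}^{n_1}$, in which the exponents belong to $\{1,2,3\}$ and consecutive indices are different. We call $L$ the \emph{length} of the element and $j_1$ its \emph{first index}.

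Given an $\epsilon$-chain $(p_s)$, we define
$$
\omega_s=
\begin{cases}
\xi_j & \text{if } p_s\in D_j^- \text{ and } p_{s+1}\in D_j^+,\\
\xi_j^{-1} & \text{if } p_s\in D_j^+ \text{ and } p_{s+1}\in D_j^-,\\
1 & \text{otherwise.}
\end{cases}
$$
In the first two cases, we say that $\omega_s$ is a \emph{letter} of index $j$ occurring at time $t_s$. For $s\le s'$, the \emph{crossing word} from $s$ to $s'$ is
$$
\omega(s,s')=\omega_{s'-1}\cdots\omega_s\in\Gamma.
$$
We also set $\omega(s',s)=\omega(s,s')^{-1}$.

\begin{prop}\label{prop:words}
There exist $\epsilon>0$ and $A>0$ such that every $\epsilon$-chain has the following properties.
\begin{enumerate}
    \item Two consecutive points never lie in two different sets $D_j$. Moreover, $\omega(s,s')$ is a product of at most $A(|t_{s'}-t_s|+1)$ powers of generators.
    \item For every $s$ and every $\alpha$, there is $s_0$ with $|t_{s_0}-t_s|\le 2r$ such that the following holds. Let $L\ge1$ be an integer, and assume that
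    $$
    t_{s_-}\le t_{s_0}-2rL\quad\text{and}\quad t_{s_+}\ge t_{s_0}+2rL.
    $$
    Then the components of $\omega(s_0,s_-)$ and $\omega(s_0,s_+)$ in $\Gamma_\alpha$ have length at least $L$, and their first indices are different.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\eta\in(0,r)$ be a lower bound for the distances between the sets $D_j$, and assume that $\epsilon<\eta/4$. If $p_s$ and $p_{s'}$ lie in two different sets $D_j$, then Definition~\ref{def:chain} implies that $|t_{s'}-t_s|\ge\eta/2$. This proves (1).

To prove (2), we fix $\alpha$. The unit tangent bundle is covered by compact sets $Q_j$, where $j\in J_\alpha$, such that the screen $j$ catches all the vectors of $Q_j$. By compactness, there is $\kappa>0$ such that, for every $v\in Q_j$:
\begin{itemize}
    \item the derivative of $h_j\circ c_v$ is at least $\kappa$ on $[-4r,4r]$,
    \item the ball of radius $\kappa$ around the crossing point $c_v(\tau)$ is contained in $D_j$.
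\end{itemize}

Let $t\in\R$, let $v$ be given by Definition~\ref{def:chain}, and choose $j\in J_\alpha$ with $v\in Q_j$. Since $h_j$ is Lipschitz, there is a constant $C$, depending only on the screens, such that
\begin{align*}
h_j(p_s)&<0 \quad\text{if } t-4r\le t_s<t+\tau-C\epsilon,\\
h_j(p_s)&>0 \quad\text{if } t+\tau+C\epsilon<t_s\le t+4r.
\end{align*}
We choose $\epsilon$ so that $(C+3)\epsilon<\min\{\kappa,r/10\}$ for every $\alpha$. Then the points $p_s$ with $|t_s-t-\tau|\le(C+2)\epsilon$ all lie in $D_j$. The first of them lies in $D_j^-$ and the last one lies in $D_j^+$.

Consider the letters of index $j$ which occur within time $7r/2$ of $t$. By the above, they all occur within time $r/10$ of $t+\tau$, no letter of another index lies between them, and their product is $\xi_j$. We call this set of letters a \emph{block}. As $t$ varies, we obtain a collection of blocks with the following properties:
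\begin{itemize}
    \item two blocks either coincide or are disjoint,
    \item every open time interval of length $2r$ contains a block,
    \item a block of index $j$ is separated from every other letter of index $j$ by a time greater than $2r$, and hence by another block.
\end{itemize}

Now consider the word formed by the letters with indices in $J_\alpha$ which occur in some bounded time interval. We replace each block contained in this word by the single letter $\xi_j$, which we call \emph{marked}. We reduce the word by repeatedly merging two adjacent powers of the same generator and deleting trivial powers.

We claim that no marked letter is ever merged, in whatever order these operations are performed. Indeed, consider the first merger involving a marked letter. It involves another power of the same generator. By the third property above, a marked letter originally lay between the two. That letter has not yet been merged, so it is still present. This contradicts the adjacency of the two powers.

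Finally, choose a block in the time interval $(t_s,t_s+2r)$, and let $\omega_{s_0}$ be its earliest letter. Let $j$ be its index. Each of the words $\omega(s_-,s_0)$ and $\omega(s_0,s_+)$ contains at least $L$ blocks. By the claim, their components in $\Gamma_\alpha$ have length at least $L$, and the first index of the component of $\omega(s_0,s_+)$ is $j$. If the component of $\omega(s_0,s_-)$ also had first index $j$, then we could reduce the two halves of $\omega(s_-,s_+)$ separately and then merge a marked letter. This contradicts the claim.
\end{proof}

For the rest of the paper, $\epsilon$ is the constant given by Proposition~\ref{prop:words}.

\section{Holonomy over the $5$-adic Numbers}\label{bigsec:adic}

We denote the $5$-adic absolute value by $|\cdot|_5$. We use the maximum norm $\|\cdot\|$ on vectors and the associated operator norm on matrices. The field $\Q_5$ contains a square root $\zeta$ of $-1$, with $\zeta\equiv2\pmod 5$. Note that $|\zeta^n-1|_5=1$ for $n=1,2,3$.

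\subsection{Quarter turns in dimension four}

\begin{lemma}\label{lem:pingpong}
For each $\alpha$, there exist orthonormal pairs $(a_j,b_j)$ in $\Q_5^4$, where $j\in J_\alpha$, with the following property. Let $\rho$ be the representation of $\Gamma_\alpha$ which sends $\xi_j$ to the quarter turn $R(a_j,b_j)$. If $u,u'\in\Gamma_\alpha$ have length at least $L\ge1$ and different first indices, then
\begin{equation}\label{equ:pingpong}
\max\{\|\rho(u)x\|,\|\rho(u')x\|\}\ge 5^L\|x\|\quad\text{for all } x\in\Q_5^4.
\end{equation}
\end{lemma}

\begin{proof}
We write a vector $x\in\Q_5^4$ as a pair $(y,z)$ consisting of a column and a row,
$$
y=\begin{pmatrix}x_1+\zeta x_2\\ x_3+\zeta x_4\end{pmatrix},
\qquad
z=\begin{pmatrix}x_1-\zeta x_2 & x_3-\zeta x_4\end{pmatrix}.
$$
Then $\langle x,x\rangle=zy$ and $\|x\|=\max\{\|y\|,\|z\|\}$.

Let $\mu\in(0,1]$ be a lower bound for $|j-j'|_5$ over distinct indices, and choose $\theta\in\Q_5$ with $|\theta|_5\ge5\mu^{-2}$. We define
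$$
w_j=\begin{pmatrix}1\\ j\end{pmatrix},
\qquad
m_j=\begin{pmatrix}-j&1\end{pmatrix},
\qquad
\ell_j=\begin{pmatrix}1&0\end{pmatrix}+\theta m_j.
$$
We have $\ell_jw_j=1$ and $m_{j'}w_j=j-j'$. The vectors
$$
a_j=(w_j,\ell_j)\quad\text{and}\quad b_j=(\zeta w_j,-\zeta\ell_j)
$$
are orthonormal. Let $G_j=I+(\zeta-1)w_j\ell_j$. The map $(y,z)\mapsto(G_jy,zG_j^{-1})$ sends $a_j$ to $b_j$ and $b_j$ to $-a_j$. It fixes their orthogonal complement, which is defined by $\ell_jy=zw_j=0$. Hence it is equal to $R(a_j,b_j)$.

We say that a non-zero column $y$ is \emph{$j$-transverse} if $|m_jy|_5\ge\mu\|y\|$. We make two observations.

First, if $j\ne j'$, then every non-zero column is $j$-transverse or $j'$-transverse. Otherwise, the identities
$$
(j'-j)y_1=m_jy-m_{j'}y\quad\text{and}\quad y_2=m_jy+jy_1
$$
would show that both coordinates of $y$ have absolute value less than $\|y\|$.

Second, let $y$ be $j$-transverse, let $n\in\{1,2,3\}$, and consider
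$$
y'=G_j^ny=y+(\zeta^n-1)(\ell_jy)\,w_j.
$$
We have $|\ell_jy|_5=|\theta|_5\,|m_jy|_5\ge5\mu^{-1}\|y\|$. The ultrametric inequality gives
$$
\|y'\|=|\ell_jy|_5\ge5\|y\|,
\qquad
|m_{j'}y'|_5=|\ell_jy|_5\,|j-j'|_5\ge\mu\|y'\|\quad\text{for } j'\ne j.
$$
In particular, $y'$ is $j'$-transverse for every $j'\ne j$.

By the first observation, a non-zero column is transverse for the first index of $u$ or for that of $u'$. By the second observation and induction, the corresponding word multiplies its norm by at least $5^L$. This proves~\eqref{equ:pingpong} for columns.

For any invertible $2\times 2$ matrix $G$, we have $(G^{-1})^\top=(\det G)^{-1}EGE^{-1}$, where $E=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Since $\det G_j=\zeta$ has absolute value one, the same estimate holds for rows. The lemma follows.
\end{proof}

\subsection{Holonomy without fixed vectors}
We now assume that $d=4k$. The following proposition is the main step in the proof of both theorems.

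\begin{prop}\label{prop:open}
Let $q_1,\ldots,q_n$ be points of $M$. There is a non-empty open set $\Omega\subset S(\Q_5)^n$ with the following property. If $w=(i_s)$ is a closed walk such that $(q_{i_s})$ is an $\epsilon$-chain, then $\Delta_w$ is defined and non-zero at every point of $\Omega$.
\end{prop}

\begin{proof}
We decompose $\Q_5^{d+1}$ as $\Q_5e\oplus V_1\oplus\cdots\oplus V_k$, where $e$ is the first basis vector and the $V_\alpha$ are coordinate subspaces of dimension four. For $j\in J_\alpha$, we place the pair $(a_j,b_j)$ of Lemma~\ref{lem:pingpong} in $V_\alpha$. The quarter turns $R(a_j,b_j)$ define a representation $\rho$ of $\Gamma$ which fixes $e$, and in which $\Gamma_\alpha$ acts only on $V_\alpha$.

\emph{Step 1: the model normals.} We define
$$
\nu_i^0=
\begin{cases}
a_j & \text{if } q_i\in D_j^-,\\
b_j & \text{if } q_i\in D_j^+,\\
e & \text{if $q_i$ lies in none of the sets $D_j$,}
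\end{cases}
\qquad\text{and}\qquad U_i=R(e,\nu_i^0).
$$
Let $w$ be as in the statement. All the constants below are independent of $w$.

By Proposition~\ref{prop:words}(1), two consecutive model normals along $w$ belong to one of the orthonormal triples $\{e,a_j,b_j\}$. They are equal or orthogonal, so $T_s^0=R(\nu^0_{i_s},\nu^0_{i_{s+1}})$ is defined. We claim that
\begin{equation}\label{equ:gauge}
T^0_s=U_{i_{s+1}}\,\rho(\omega_s)\,U_{i_s}^{-1}.
\end{equation}
This is clear when the two normals are equal or when one of them is $e$. In the remaining cases, it follows from the identity
$$
R(b_j,e)\,R(a_j,b_j)\,R(e,a_j)=R(a_j,b_j).
$$
To check this identity, note that the left side sends $e$, $a_j$, $b_j$ to $e$, $b_j$, $-a_j$ respectively, and fixes the orthogonal complement of these vectors.

\emph{Step 2: expansion in the model.} For $s\le s'$, we write $T^0(s,s')=T^0_{s'-1}\cdots T^0_s$ and $T^0(s',s)=T^0(s,s')^{-1}$. By~\eqref{equ:gauge},
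$$
T^0(s,s')=U_{i_{s'}}\,\rho(\omega(s,s'))\,U_{i_s}^{-1}.
$$
The generators have finite order, so their powers have bounded norm. Proposition~\ref{prop:words}(1) shows that, for every $\tau>0$, there is a constant $C(\tau)$ such that
\begin{equation}\label{equ:bounded}
\|T^0(s,s')\|\le C(\tau)\quad\text{whenever } |t_{s'}-t_s|\le\tau.
\end{equation}

Let $x$ be orthogonal to $\nu^0_{i_s}$. Then $U_{i_s}^{-1}x$ belongs to $V_1\oplus\cdots\oplus V_k$. Choose $\alpha$ such that its component in $V_\alpha$ has maximal norm, and let $s_0$ be given by Proposition~\ref{prop:words}(2). Since $|t_{s_0}-t_s|\le2r$, the component of $\rho(\omega(s,s_0))U_{i_s}^{-1}x$ in $V_\alpha$ has norm at least a fixed positive multiple of $\|x\|$.

Given $L\ge1$, choose $s_-<s_0<s_+$ with $2rL\le|t_{s_\pm}-t_{s_0}|\le2rL+\epsilon$. Proposition~\ref{prop:words}(2) and Lemma~\ref{lem:pingpong} give
$$
\max\{\|T^0(s,s_-)x\|,\|T^0(s,s_+)x\|\}\ge c\,5^L\|x\|,
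$$
where $c>0$ does not depend on $L$. We fix $L$ with $c\,5^L\ge5$ and set $\tau=2r(L+1)+\epsilon$. We have shown that, for every $s$ and every $x$ orthogonal to $\nu^0_{i_s}$, there is $s'$ such that
\begin{equation}\label{equ:expansion}
|t_{s'}-t_s|\le\tau\quad\text{and}\quad\|T^0(s,s')x\|\ge5\|x\|.
\end{equation}

\emph{Step 3: perturbation.} Let $\Omega$ be the set of $\nu\in S(\Q_5)^n$ such that $\|\nu_i-\nu_i^0\|<\lambda$ for all $i$, where $\lambda>0$ is small. For $\nu\in\Omega$, the maps $T_s$ are defined, and
$$
T_s=T_s^0(I+E_s)\quad\text{with}\quad\|E_s\|\le C_1\lambda.
$$
We define $T(s,s')$ in the same way as $T^0(s,s')$. For $s\le s'$, the matrix $T^0(s,s')^{-1}T(s,s')$ is a product of the matrices
$$
I+T^0(s,s'')^{-1}E_{s''}T^0(s,s''),\qquad s\le s''<s'.
$$
If $t_{s'}-t_s\le\tau$, then by~\eqref{equ:bounded} each of them lies within $C_1C(\tau)^2\lambda$ of $I$. By the ultrametric inequality, the matrices within a given distance less than one of $I$ form a group. Hence, regardless of the number of factors,
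\begin{equation}\label{equ:perturbation}
\|T(s,s')-T^0(s,s')\|\le C_2\lambda\quad\text{whenever } |t_{s'}-t_s|\le\tau.
\end{equation}
Here the case $s'<s$ follows by taking inverses.

Assume that $\Delta_w(\nu)=0$. Then there is a non-zero periodic parallel field $(v_s)$. Choose $s$ such that $\|v_s\|$ is maximal. The vector
$$
x=v_s-\langle v_s,\nu^0_{i_s}\rangle\,\nu^0_{i_s}
$$
is orthogonal to $\nu^0_{i_s}$. Since $v_s$ is orthogonal to $\nu_{i_s}$, we have $\|x-v_s\|\le C_3\lambda\|v_s\|$. Let $s'$ be given by~\eqref{equ:expansion}. If $\lambda$ is small enough, independently of $w$, then $\|x\|=\|v_s\|$, and~\eqref{equ:bounded} and~\eqref{equ:perturbation} give
$$
\|v_{s'}-T^0(s,s')x\|\le\|v_s\|.
$$
It follows that $\|v_{s'}\|\ge5\|v_s\|$, which contradicts the choice of $s$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:generic} and~\ref{thm:rational}}\label{bigsec:proofs}

We keep the assumption $d=4k$. Let $\delta$ be the constant given by Lemma~\ref{lem:shadow} for our choice of $\epsilon$. It depends only on $K$.

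\subsection{Proofs of the theorems}
We use the following standard approximation property.

\begin{lemma}\label{lem:approx}
The set $S(\Q)$ is dense in $S(\R)\times S(\Q_5)$.
\end{lemma}

\begin{proof}
Over both fields, the inverse stereographic projection
$$
u\longmapsto\left(\frac{1-\langle u,u\rangle}{1+\langle u,u\rangle},\ \frac{2u}{1+\langle u,u\rangle}\right)
$$
is a homeomorphism from $\{u:\langle u,u\rangle\ne-1\}$ onto the dense subset of the sphere where the first coordinate is not $-1$. It sends rational points to rational points. The lemma follows because $\Q$ is dense in $\R\times\Q_5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $P$ be a generic polytope within Hausdorff distance $\delta$ of $K$, with normals $\nu=(\nu_1,\ldots,\nu_n)$. Every point $x\in\partial P$ is within $\delta$ of $M$. This is clear if $x\notin K$. If $x\in K$, the ray from $x$ along an outer normal of $P$ leaves $K$ after a distance at most $\delta$. We can therefore choose points $q_i\in M$ within $\delta$ of the facets $F_i$. Let $\Omega$ be given by Proposition~\ref{prop:open}.

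Assume that $P$ has a parallel return, with itinerary $w=(i_s)$. By Lemma~\ref{lem:vanish}, the numerator of $\Delta_w$ vanishes at $\nu$. Since $P$ is generic, it vanishes on $S(\R)^n$, and in particular on $S(\Q)^n$.

On the other hand, $(q_{i_s})$ is an $\epsilon$-chain by Lemma~\ref{lem:shadow}. Hence $\Delta_w$ is defined and non-zero on $\Omega$. By Lemma~\ref{lem:approx}, the set $\Omega$ contains a point of $S(\Q)^n$. This is a contradiction.

Thus $P$ has no parallel return. By Lemma~\ref{lem:regular}, it has no closed geodesic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rational}]
Smooth strictly convex bodies are dense among convex bodies, so it is enough to approximate $K$. Let $0<\delta'<\delta$. Choose distinct points $q_1,\ldots,q_n\in M$ such that the circumscribed polytope
$$
P_0=\{x:\langle N(q_i),x-q_i\rangle\le0\text{ for all } i\}
$$
is within $\delta'/2$ of $K$. By strict convexity, $q_i$ lies in the relative interior of the $i$-th facet of $P_0$. Let $\Omega$ be given by Proposition~\ref{prop:open} for these points.

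By Lemma~\ref{lem:approx}, there is $\nu\in S(\Q)^n\cap\Omega$ such that each $\nu_i$ is as close as we wish to $N(q_i)$ in $\R^{d+1}$. Choose rational numbers $\lambda_i$ close to $\langle N(q_i),q_i\rangle$. If these approximations are good enough, then
$$
P=\{x:\langle\nu_i,x\rangle\le\lambda_i\text{ for all } i\}
$$
is a polytope with $n$ facets, it is within $\delta'$ of $K$, and its $i$-th facet is within $\delta$ of $q_i$. Its vertices are rational.

Assume that $w$ is the itinerary of a parallel return on $P$. Lemma~\ref{lem:vanish} shows that the rational number $\Delta_w(\nu)$ is zero. Lemma~\ref{lem:shadow} and Proposition~\ref{prop:open} show that it is non-zero in $\Q_5$. Hence $P$ has no parallel return, and by Lemma~\ref{lem:regular} no closed geodesic. A suitable dilate of $P$ has integer vertices.
\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
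A polynomial which does not vanish identically on $(\mathbb S^d)^n$ vanishes on a set of measure zero, and there are countably many polynomials with rational coefficients. Hence, almost surely, $(\nu_1,\ldots,\nu_n)$ satisfies the condition of Definition~\ref{def:generic} for every $n$. Almost surely, the sequence $(\nu_i)$ is also dense in $\mathbb S^d$, so $P_n$ is eventually bounded and converges to the unit ball. We conclude by Theorem~\ref{thm:generic}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:manifolds}]
Let $P$ be a polytope without closed geodesics which is close to the unit ball. The total angle of $\partial P$ around a $(d-2)$-face is $2\pi$ minus the area of the spherical polygon formed by the unit outer normals along that face. These polygons are small, so we may assume that all the total angles exceed $\pi$.

Let $X$ be a closed oriented piecewise linear $d$-manifold. We recall Alexander's construction~\cite{Alex} of a branched covering of the sphere by $X$. Take the barycentric subdivision of a triangulation, and label each vertex by the dimension of the corresponding simplex. The labels identify each $d$-simplex with the standard simplex. Send it to one half or the other of the double of the standard simplex, according to whether this identification preserves orientation. We compose with a piecewise linear homeomorphism onto $\partial P$. After subdividing, we obtain a simplicial map $f\colon X\to\partial P$ which is injective and orientation preserving on each $d$-simplex. We equip $X$ with the pull-back flat cone metric.

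The total angle around a $(d-2)$-simplex of $X$ is $m\vartheta$, where $m\ge1$ is the local degree of $f$ and $\vartheta>\pi$ is the total angle around its image. If it equals $2\pi$, then $m=1$. Hence $f$ is not branched along any $(d-2)$-simplex containing a non-singular point.

It follows that $f$ is a local homeomorphism, and so a local isometry, at every non-singular point. Indeed, by induction on the codimension, $f$ induces a covering map on the link of each non-singular simplex of codimension at least three, and these links are simply connected spheres. A regular closed geodesic of $X$ would therefore map to a closed geodesic on $P$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typical}]
For a positive integer $m$, let $\mathcal F_m$ be the set of convex bodies whose boundary contains a closed geodesic of length at most $m$, all of whose arcs of length $1/m$ are shortest paths. Such a geodesic has length at least $2/m$. Every convex body with a closed geodesic belongs to some $\mathcal F_m$.

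We use the classical convergence theorem for intrinsic metrics; see~\cite{Bus}. It states that if convex bodies $K_l$ converge to a convex body $K_\infty$, and if points $x_l,y_l\in\partial K_l$ converge to $x,y$, then the distance between $x_l$ and $y_l$ in $\partial K_l$ converges to the distance between $x$ and $y$ in $\partial K_\infty$. Together with the Arzel\`a--Ascoli theorem, this shows that $\mathcal F_m$ is closed. By Theorem~\ref{thm:rational}, its complement is dense. Hence the union of the sets $\mathcal F_m$ is meager.
\end{proof}

\subsection{Examples}
We end with two examples concerning the hypotheses of Theorem~\ref{thm:generic}. The first one shows that closeness to a smooth body is not sufficient.

\begin{Ex}\label{ex:belt}
Let $C$ be a great circle of $\mathbb S^d$. Consider a polytope circumscribed about $\mathbb S^d$, as close to the ball as we wish, with no point of tangency on $C$. It contains $C$ in its interior. We cut it further by the tangent hyperplanes at many equally spaced points of $C$. The plane of $C$ then meets the boundary in a regular polygon, which lies in the new facets and crosses their common ridges orthogonally. This polygon is a closed geodesic.
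\end{Ex}

The second example shows that genericity is not sufficient either.

\begin{Ex}\label{ex:prism}
Let $d\ge2$, and let $x_0,\ldots,x_d$ be the vertices of a regular simplex centered at the origin of $\R^d$, with indices taken modulo $d+1$. Set
$$
n_i=2x_i-x_{i-1}-x_{i+1}
\quad\text{and}\quad
Q=\{x:\langle n_i,x-x_i\rangle\le0\text{ for all } i\}.
$$
The only linear relation between the $n_i$ is $\sum n_i=0$, so $Q$ is a simplex. Each $x_i$ lies in the relative interior of a facet, and the closed polygon $x_0x_1\cdots x_d$ is a periodic billiard path in $Q$.

Let $\sigma_i$ be the reflection in the $i$-th facet of $Q$. The isometry $\sigma=\sigma_d\cdots\sigma_0$ preserves the oriented line from $x_d$ to $x_0$. A product of $d$ linear reflections with independent normals fixes no non-zero vector. Hence the fixed space of the linear part of $\sigma$ has dimension exactly one.

Let $\eta>0$ be small, and let $Q'$ be obtained from $Q$ by pushing each facet inwards by $\eta/2$. The billiard path, traversed twice, gives a closed geodesic on the prism $Q'\times[0,\eta]$. It alternates between the bottom and the top, crossing one lateral facet at each passage.

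We claim that this closed geodesic survives every small perturbation of the facet hyperplanes. Let $H$ and $H'$ be the perturbed bottom and top hyperplanes. Let $\iota$ be the reflection of $\R^{d+1}$ which exchanges them and is close to the symmetry of the prism. Let $\phi_i\colon H\to H'$ be the unfolding across the $i$-th lateral facet. Then $\sigma_i'=\iota\phi_i$ is an isometry of $H$ close to $\sigma_i$, so it reverses orientation. When the three normals involved are linearly independent, $\sigma_i'$ fixes the $(d-2)$-dimensional intersection of the three hyperplanes, so it is a reflection. By continuity, it is a reflection in all cases. Therefore $\phi_i^{-1}\iota=\sigma_i'$ as well.

Thus, after identifying $H'$ with $H$ by $\iota$, crossing the $i$-th lateral facet in either direction acts on lines by $\sigma_i'$. The linear part of $\sigma'=\sigma_d'\cdots\sigma_0'$ has determinant $(-1)^{d+1}$, so it has the eigenvalue $1$. This eigenvalue is simple because $\sigma'$ is close to $\sigma$. Hence $\sigma'$ preserves an oriented line close to the one preserved by $\sigma$. This line gives a closed geodesic on the perturbed polytope.
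\end{Ex}

\end{document}
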